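\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\hM}{\widehat{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\mult}{mult}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Two-dimensional Ramanujan complexes are cocycle expanders}
\author{Claude}
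\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The first bounded degree topological expanders of dimension two were found by Kaufman, Kazhdan and Lubotzky. They are the $2$-skeletons of $3$-dimensional Ramanujan complexes over a large residue field $\F_q$. These authors expected that Ramanujan complexes are themselves $\F_2$-cocycle expanders, with no passage to a skeleton. We prove this for the two-dimensional Ramanujan complexes of Lubotzky, Samuels and Vishne, for every prime power $q$ other than $2,4,8$. The same inequality holds for every $q$ when the coefficients lie in any finite group of order prime to $q$. The proof realizes the complex as the intersection pattern of an ample divisor on a threefold, and applies Grothendieck's Lefschetz theorem for covers.
\end{abstract}

\section{Introduction}

Edge expansion of a graph is an isoperimetric inequality for the coboundary map from vertices to edges. Linial and Meshulam~\cite{LM} and Gromov~\cite{Gro} extended this inequality to simplicial complexes. Gromov also showed that it forces \emph{topological overlapping}: every continuous map from the complex to a Euclidean space of the same dimension sends a fixed fraction of the top faces over one point.

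Let us recall the terminology. Let $X$ be a finite pure complex of dimension $d$, and let $X(i)$ be its set of $i$-faces. Write $B^i\subseteq Z^i\subseteq C^i$ for the coboundaries, cocycles and cochains over $\F_2$, where $B^0$ consists of the constants. The norm $\|\alpha\|$ of $\alpha\in C^i$ is the probability that a random $i$-face of a random $d$-face lies in the support of $\alpha$.

\begin{definition}
The complex $X$ is an \emph{$\epsilon$-cocycle expander} if
\begin{equation}\label{eq:exp}
\|\delta\alpha\|\ \ge\ \epsilon\cdot\dist(\alpha,Z^i)\qquad\text{for all }\alpha\in C^i,\quad 0\le i\le d-1 .
\end{equation}
It is an \emph{$\epsilon$-cosystolic expander} if, in addition, all elements of $Z^i\setminus B^i$ have norm at least $\epsilon$ for these $i$. It is an \emph{$\epsilon$-coboundary expander} if \eqref{eq:exp} holds and $Z^i=B^i$ for these $i$.
\end{definition}

Kaufman, Kazhdan and Lubotzky~\cite{KKL,KKL2} proved that for large $q$ the $2$-skeletons of the $3$-dimensional Ramanujan complexes over $\F_q((t))$ are cosystolic expanders. They deduced that these are topological expanders, which answered a question of Gromov. Evra and Kaufman~\cite{EK} extended this to the $(d-1)$-skeletons of $d$-dimensional Ramanujan complexes. Kaufman and Mass~\cite{KM} allowed any group of coefficients, and Dikstein and Dinur~\cite{DD} made the constants independent of $q$ and of the ambient dimension. Bounded degree coboundary expanders are now known too, by Chapman and Lubotzky~\cite{CL} in dimension two and by~\cite{OAI} in all dimensions.

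The results just quoted on Ramanujan complexes prove \eqref{eq:exp} only for $i\le d-2$. They rest on the relations that $\delta\alpha$ satisfies on faces of dimension $i+2$, and for $i=d-1$ there are no such faces. For $d=2$ and $i=1$ the known inequalities are of another kind. They concern real cochains in the $\ell^2$ norm~\cite{Gar}, integral cochains in the $\ell^1$ norm~\cite{BS}, or $\F_2$-cochains that are already small and locally minimal~\cite[Section 6]{KKL}. The following question was thus left open. A positive answer is predicted in~\cite[Section 2]{KKL}.

\begin{question}\label{q}
Are the $d$-dimensional Ramanujan complexes over a fixed local field themselves a family of cocycle expanders?
\end{question}

We answer it for $d=2$. The \emph{congruence quotients} below are defined in Section~\ref{sec:ram}. They include all the two-dimensional Ramanujan complexes constructed in~\cite{LSV2}, partite or not.

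\begin{thm}\label{thm:main}
Let $q\notin\{2,4,8\}$ be a prime power. There is $\epsilon=\epsilon(q)>0$ such that every congruence quotient $Y$ of the building of $PGL_3(\F_q((t)))$ is an $\epsilon$-cosystolic expander over $\F_2$. Consequently there is $c=c(q)>0$ such that every continuous map from $Y$ to a surface sends at least $c|Y(2)|$ triangles over one point.
\end{thm}

Compared with the main theorem of~\cite{KKL}, no skeleton is taken and $q$ need not be large. Every vertex lies in $(q+1)(q^2+q+1)$ triangles, which is $52$ for $q=3$. It also follows that $Y$ is an $\epsilon$-coboundary expander whenever $H^1(Y,\F_2)=0$. That vanishing is where~\cite{KKL} appeals to Serre's conjecture, and we do not study it here.

The main point is the inequality in degree one, which holds for more general coefficients.

\begin{thm}\label{thm:groups}
For every prime power $q$ there is $\epsilon=\epsilon(q)>0$ with the following property. Let $Y$ be a congruence quotient of the building of $PGL_3(\F_q((t)))$, and let $\Phi$ be a finite group. Assume that
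\begin{equation}\label{eq:adm}
|\Phi|\text{ is prime to }q,\qquad\text{or}\qquad \Phi\text{ is abelian and }q\ge16 .
\end{equation}
Then $\|\delta\alpha\|\ge\epsilon\cdot\dist(\alpha,Z^1(Y,\Phi))$ for every $\alpha\in C^1(Y,\Phi)$.
\end{thm}

The proof finds the missing third dimension in algebraic geometry. After passing to a cover, the complex records how the components of an ample divisor on a threefold $M$ meet. A cochain with small coboundary defines an unramified cover of most of this divisor. A dimension count shows that this part of the divisor is still ample after a modification which affects few components. Grothendieck's Lefschetz theorem then extends the cover to a branched cover of $M$, whose branch locus meets few components. Finally, the Ramanujan property shows that such a branch locus meets no component at all. So the cover is unramified along the whole divisor, and it gives a cocycle close to the original cochain.

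Several ingredients are borrowed. The threefold is a moduli space of Drinfeld's shtukas~\cite{Dri,Laf97}. It is an affine analogue of the compactified Coxeter varieties of Deligne and Lusztig, and the use of an ample boundary divisor is modelled on~\cite[Section 9]{DL}. Lemma~\ref{lem:sep} adapts an argument of Musta\c{t}\u{a} and Schwede~\cite{MS}.

Sections~\ref{sec:coc} and~\ref{sec:top} contain preliminaries. The main technical result is stated in Section~\ref{sec:ram}, and both theorems are deduced from it in Section~\ref{sec:proof}. It is proved in Sections~\ref{sec:three}--\ref{sec:branch}.

\section{Cocycle expansion}\label{sec:coc}

From now on, finite complexes are two-dimensional, and every vertex link is the incidence graph of the plane $\PP^2(\F_q)$. Put $\nu=q^2+q+1$. Each vertex has $2\nu$ neighbors and each edge lies in $q+1$ triangles, so all norms are normalized counting measures. The third vertex of a triangle containing an edge is called an \emph{apex} of that edge.

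Let $\Phi$ be a finite group. A cochain $\alpha\in C^1(X,\Phi)$ is a function on oriented edges with $\alpha(y,x)=\alpha(x,y)^{-1}$. It \emph{violates} the triangle $xyz$ if $\alpha(x,y)\alpha(y,z)\alpha(z,x)\ne1$. The fraction of violated triangles is $\|\delta\alpha\|$, and $Z^1(X,\Phi)$ is the set of cochains that violate none. The distance between two cochains is the fraction of edges on which they differ. For $b:X(0)\to\Phi$, let $\|b\|$ be the fraction of vertices with $b(x)\ne1$, and put
\[
\alpha^b(x,y)=b(x)^{-1}\alpha(x,y)\,b(y).
\]
Then $\dist(\alpha,\alpha^b)\le2\|b\|$.

The second normalized eigenvalue of a link is $\lambda_0=\sqrt q/(q+1)\le\sqrt2/3$. If $X$ is connected, that of its $1$-skeleton is at most $\lambda_0/(1-\lambda_0)<9/10$, by~\cite{Opp}. Hence, for every $A\subseteq X(0)$,
\begin{equation}\label{eq:cheeger}
|E(A,\bar A)|\ \ge\ \frac{2\nu}{10}\cdot\frac{|A|\,|\bar A|}{|X(0)|}.
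\end{equation}
We need two consequences of this inequality. The first is the usual deduction of a systolic bound from the expansion of covers.

\begin{lemma}\label{lem:close}
Let $X$ be connected, and let $\zeta,\zeta'\in Z^1(X,\Phi)$ be at distance at most $\vartheta<1/20$. Then $\zeta'=\zeta^b$ for some $b$ with $\|b\|\le20\vartheta$.
\end{lemma}

\begin{proof}
Let $n=|X(0)|$. For each edge $xy$, join $(x,g)$ to $(y,g')$ in $X(0)\times\Phi$ if $\zeta'(x,y)=g^{-1}\zeta(x,y)g'$. Since $\zeta$ and $\zeta'$ are cocycles, this graph is the $1$-skeleton of a covering of $X$. At most $2\vartheta\nu n$ edges leave the set $A=X(0)\times\{1\}$. Applying \eqref{eq:cheeger} to the vertex set $U$ of each component gives
\[
\sum_U \frac{|U\cap A|\,|U\setminus A|}{|U|}\le10\vartheta n .
\]
So the components with $|U\cap A|\le|U|/2$ contain at most $20\vartheta n<n$ points of $A$. Some component therefore has $|U\cap A|>|U|/2$. It has degree one over $X$, and $|U\setminus A|\le20\vartheta n$. It is the graph of the required $b$.
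\end{proof}

\begin{lemma}\label{lem:descent}
Let $X\to Y$ be a connected finite Galois covering, and let $\tilde\alpha$ be the pullback of $\alpha\in C^1(Y,\Phi)$. If $\dist(\tilde\alpha,Z^1(X,\Phi))\le\vartheta<1/200$, then $\dist(\alpha,Z^1(Y,\Phi))\le81\vartheta$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cocycle within distance $\vartheta$ of $\tilde\alpha$. For each deck transformation $g$ we have $\dist(\zeta,g^*\zeta)\le2\vartheta$. Hence $g^*\zeta=\zeta^{b_g}$ with $\|b_g\|\le40\vartheta<1/5$. The functions $b_{gh}(x)$ and $b_h(x)b_g(hx)$ both carry $\zeta$ to $(gh)^*\zeta$, and there is a vertex where both equal $1$. As $X$ is connected, they coincide.

Choose a uniformly random lift $s(y)$ of each vertex $y$ of $Y$, and put $b(gs(y))=b_g(s(y))^{-1}$. Then $b(gx)=b_g(x)^{-1}b(x)$ for all $g$ and $x$. So $\zeta^b$ is invariant, and it descends to a cocycle on $Y$. The expectation of $\|b\|$ is the average of the $\|b_g\|$. Thus $\dist(\zeta,\zeta^b)\le80\vartheta$ for some choice of $s$.
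\end{proof}

\section{Topological overlapping}\label{sec:top}

We use Gromov's criterion in the form proved by Dotterrer, Kaufman and Wagner.

\begin{thm}[\cite{Gro,DKW}]\label{thm:gromov}
For every $\epsilon>0$ and $\Delta$ there is $c>0$ with the following property. Let $X$ be a two-dimensional $\epsilon$-cosystolic expander over $\F_2$ with vertex degrees at most $\Delta$. Then every continuous map from $X$ to a surface sends at least $c|X(2)|$ triangles over one point.
\end{thm}

The statement in~\cite{DKW} has a local sparsity hypothesis in place of the degree bound. That hypothesis holds once $X$ is large in terms of $\epsilon$ and $\Delta$. For complexes of bounded size the conclusion is trivial. The surface need not be orientable, because the coefficients are $\F_2$.

\section{An extension theorem for Ramanujan complexes}\label{sec:ram}

Let $\cC$ be a smooth projective geometrically connected curve over $\F_q$, of characteristic $p$, with function field $K$. Let $v\in\cC(\F_q)$ and $F=K_v\cong\F_q((t))$, and let $\cB$ be the building of $PGL_3(F)$. Fix a central division algebra $D$ of degree $3$ over $K$ that splits at $v$, and a sheaf $\cD$ of maximal orders in $D$. For a nonzero effective divisor $\fn$ on $\cC-v$, put
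\[
\Gamma_\fn=\{\gamma\in\cD(\cC-v)^\times:\ \gamma\equiv1\bmod\fn\}.
\]
This group embeds in $PGL_3(F)$ as a cocompact lattice. It preserves the types $0,1,2$ of the vertices, because its reduced norms are constants. It is torsion free, because it embeds in a pro-$p$ group while the torsion of $D^\times$ has order prime to $p$. In particular its vertex stabilizers are trivial.

\begin{definition}
A \emph{congruence quotient} is a simplicial complex $Y=\Gamma\backslash\cB$ covered by $\cB$, where $\Gamma\le D^\times/K^\times$ acts freely and contains the image of some $\Gamma_\fn$ with finite index.
\end{definition}

The complexes of~\cite{LSV2} arise for $\cC=\PP^1$, with $\Gamma$ a congruence subgroup of the Cartwright--Steger lattice. All constants below depend only on $q$, and not on $\cC$, $D$, $\Gamma$ or $\Phi$.

Let $X=\Gamma_\fn\backslash\cB$ be a congruence quotient. For an edge $xy$, write $x\to y$ if $\type(y)\equiv\type(x)+1\pmod3$. Let $T_{i,j}$ be the Hecke operator on functions on $X(0)$ that sums over the vertices at vector distance $(i,j)$ in $\cB$. Thus $T=T_{1,0}$ sums over out-neighbors, and $T^*=T_{0,1}$ sums over in-neighbors. These operators commute. They preserve the space of functions of the type, and also its orthogonal complement $L^2_0$. We use the following properties.

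\begin{description}
\item[$(A)$] On $L^2_0$, the norm of $T$ is at most $3q$, and the norm of $T_{i,j}$ is at most $C_0(i+j+1)^3q^{i+j}$.
\item[$(B)$] The sphere of radius $(i,j)$ in $\cB$ has at least $q^{2(i+j)}$ vertices. The stabilizer of a vertex in $PGL_3(F)$ is transitive on the sectors with that tip. The pointwise stabilizer of a half-apartment is transitive on the $q$ outer apexes of any edge of its wall.
\item[$(C)$] Call a path $x_0\to x_1\to\dots\to x_k$ \emph{straight} if no $x_{i+1}$ is an apex of $x_{i-1}x_i$. An edge has $q^2$ straight continuations, and $T_{k,0}$ sums over the ends of the straight paths of length $k$.
\end{description}

Properties $(B)$ and $(C)$ are standard facts about $\cB$. Property $(A)$ is the Ramanujan property, obtained as in~\cite{LSV1}. Since $3$ is prime, an automorphic representation of $D^\times$ that is not one-dimensional corresponds to a cuspidal representation of $GL_3$~\cite{BR}. That representation is tempered at $v$~\cite{Laf02}. So the norms on $L^2_0$ are at most the norms on $\ell^2(\cB(0))$, which are computed in~\cite{CM}.

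We write $|f|$ for the $\ell^2$ norm of a function on $X(0)$, and $\bar f$ for its projection to the functions of the type. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:small}
|\bar f|^2\le3\theta|f|^2\qquad\text{if $f$ is supported on at most $\theta|X(0)|$ vertices.}
\end{equation}

Here is the main technical result.

\begin{thm}\label{thm:ext}
There are $\theta_0,C_1>0$, depending only on $q$, with the following property. Let $X=\Gamma_\fn\backslash\cB$ be a congruence quotient, and let $\Phi$ satisfy \eqref{eq:adm}. Let $S\subseteq X(0)$ with $|S|\le\theta_0|X(0)|$. Suppose that $\alpha\in C^1(X,\Phi)$ violates no triangle disjoint from $S$. Then there are a set $S'\subseteq X(0)$ with $|S'|\le C_1|S|$ and a cocycle $\zeta\in Z^1(X,\Phi)$ that agrees with $\alpha$ on all edges disjoint from $S'$.
\end{thm}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
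Let $Y=\Gamma\backslash\cB$ with $\Gamma\supseteq\Gamma_\fn$. The normal core $\Gamma'$ of $\Gamma_\fn$ in $\Gamma$ is a finite intersection of $D^\times$-conjugates of $\Gamma_\fn$. So it contains $\Gamma_{\fn'}$ for some $\fn'\ge\fn$. Put $X=\Gamma_{\fn'}\backslash\cB$. Both coverings $X\to\Gamma'\backslash\cB\to Y$ are Galois.

Let $\tilde\alpha$ be the pullback of $\alpha$ to $X$, and let $S$ be the set of vertices of its violated triangles. Then $|S|\le(q+1)\nu\|\delta\alpha\|\,|X(0)|$. Suppose that $\|\delta\alpha\|\le\eta$, for a small enough $\eta=\eta(q)$. Theorem~\ref{thm:ext} gives
\[
\dist(\tilde\alpha,Z^1(X,\Phi))\le\frac{2|S'|}{|X(0)|}\le2C_1(q+1)\nu\,\|\delta\alpha\| .
\]
Two applications of Lemma~\ref{lem:descent} give the same bound on $Y$, multiplied by $81^2$. If $\|\delta\alpha\|>\eta$, then $\dist(\alpha,Z^1(Y,\Phi))\le1<\|\delta\alpha\|/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
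The group $\F_2$ satisfies \eqref{eq:adm} when $q\notin\{2,4,8\}$. So \eqref{eq:exp} holds for $i=1$ by Theorem~\ref{thm:groups}, and for $i=0$ by \eqref{eq:cheeger}. We have $Z^0=B^0$ because $Y$ is connected. By Lemma~\ref{lem:close}, a $1$-cocycle of norm less than $1/20$ is a coboundary. Hence $Y$ is a cosystolic expander, and Theorem~\ref{thm:gromov} applies.
\end{proof}

\section{A threefold attached to a Ramanujan complex}\label{sec:three}

For the rest of the paper $X=\Gamma_\fn\backslash\cB$, and varieties are defined over $\overline{\F}_q$.

\begin{proposition}\label{prop:M}
There are a smooth irreducible threefold $M$, open in a projective variety $W$, and a projective simple normal crossing divisor $\partial M=\bigcup_{x\in X(0)}M_x$ on $M$, with the following properties.
\begin{enumerate}
\item Two components meet exactly when they correspond to an edge $xy$, and then $C_{xy}=M_x\cap M_y\cong\PP^1$. Three components meet exactly when they correspond to a triangle, and then they meet in one point.
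\item The surface $M_x$ is the blow-up of $\PP^2$ at its $\F_q$-points. The neighbors of $x$ have two types in $\{0,1,2\}$. Those of the smaller type cut out the exceptional curves. Those of the larger type cut out the strict transforms of the $\F_q$-lines.
\item There are positive integers $a_0,a_1,a_2$, depending only on $q$, such that $H=\sum_xa_{\type(x)}M_x$ is ample on $W$ and very ample on each $M_x$.
\end{enumerate}
\end{proposition}

The variety $W$ comes from the following classical argument; compare~\cite[III.4.2]{Har}.

\begin{lemma}\label{lem:model}
Let $U$ be an integral, separated, Cohen--Macaulay algebraic space of finite type. Let $P\ne0$ be an effective Cartier divisor on $U$ that is proper, with $\cO(P)|_P$ ample. Then an open neighborhood of $P$ is open in a projective variety that satisfies Serre's condition $S_2$ and on which $P$ is ample.
\end{lemma}

\begin{proof}
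Choose an integral compactification $\bar U$, by~\cite{CLO}. For large $m$ we have $H^1(P,\cO(mP))=0$, so $H^1(\bar U,\cO((m-1)P))\to H^1(\bar U,\cO(mP))$ is onto. These spaces have finite dimension, so the map is eventually bijective. Then $H^0(\bar U,\cO(mP))\to H^0(P,\cO(mP))$ is onto, and $|mP|$ has no base points.

The resulting morphism to projective space is finite on $P$, and $P$ is set-theoretically the preimage of a hyperplane. Its Stein factorization is therefore an isomorphism near $P$, and $P$ is ample on the target. Finally, replace the target by its $S_2$-ification. This is a finite map and changes nothing near $P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:M}]
\emph{The moduli problem.} Consider locally free right $\cD$-modules of rank one on $\cC$, trivialized along $\fn$. They form a smooth algebraic stack, locally of finite type over $\F_q$~\cite[I.2]{Laf97}. Let $\sigma$ denote pullback by the $q$-Frobenius of the parameter scheme. The stack of such modules with an isomorphism $\cE\cong\sigma\cE$ is the constant stack given by the groupoid of modules defined over $\F_q$~\cite[I.3]{Laf97}.

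By Morita equivalence, the fiber of $\cE$ at $v$ amounts to a space of dimension $3$. Let $\cP$ be the stack of modules with a full flag in this space. Equivalently, $\cP$ classifies chains
\[
\cdots\subset\cE_i\subset\cE_{i+1}\subset\cdots,\qquad\cE_{i+3}=\cE_i(v),
\]
whose successive quotients correspond to lines. We say that $\cE_i$ has type $i\bmod3$. Forgetting the terms of one type is a $\PP^1$-bundle.

Let $\cS$ be the stack of quadruples $(\xi_0,\xi_1,\xi_2,\xi_3)$ in $\cP$, where $\xi_j$ and $\xi_{j+1}$ are identified except in type $j$, together with an isomorphism $\xi_3\cong\sigma\xi_0$. Let $\Delta_j\subset\cS$ be the locus where $\xi_j=\xi_{j+1}$.

\emph{Smoothness.} The Frobenius of a square-zero thickening factors through the original scheme. So when we deform a point of $\cS$, the deformation of $\xi_3\cong\sigma\xi_0$ is prescribed. It remains to deform $\xi_2,\xi_1,\xi_0$ in turn. This is a tower of three $\PP^1$-bundles, and the $\Delta_j$ are given by one section at each stage. Hence $\cS$ is a smooth Deligne--Mumford stack of dimension $3$, and the $\Delta_j$ are smooth divisors that meet transversally.

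\emph{Separatedness.} A point of $\cS$ gives an isomorphism $\varphi:\sigma\cE_0\to\cE_0$ away from $v$. Take two points over a discrete valuation ring, and an isomorphism $f$ between their generic fibers. Let $a$ be the order of vanishing of $f$ along the special fiber of the curve. The identity $f\circ\varphi=\varphi'\circ\sigma f$ gives $a=qa$, so $a=0$. The same holds for $f^{-1}$, so $f$ extends to an isomorphism. Thus $\cS$ is separated. Its points without automorphisms then form an open algebraic subspace.

\emph{The boundary.} On $\Delta_j$ the module $\cE_j$ is never changed, so it is defined over $\F_q$. The rest of $\xi_0$ is a flag $(P,L)$, consisting of a point and a line in a projective plane over $\F_q$. For $j=0,2$ the point has the smaller type and is changed first, so the only condition is $\sigma P\subset L$. The flags with $P,\sigma P\subset L$ form the blow-up of the plane at its rational points. The exceptional curves are the loci where $P$ is rational, and the strict transforms of the rational lines are the loci where $L$ is rational. For $j=1$ the line is changed first, and we get the dual description.

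Now keep only the modules $\cE_j$ that agree with $\cD$ and its level structure away from $v$, with degrees normalized by $\deg\cE_0=\deg\cD$. They correspond to the vertices of $\cB$ of type $j$, modulo $\Gamma_\fn$. Their automorphism groups are the vertex stabilizers, which are trivial. We obtain surfaces $M_x$, for $x\in X(0)$, whose union $\partial M$ is open and closed in $\bigcup_j\Delta_j$. In the same way, rational chains of two or three types correspond to the edges and triangles of $X$. This proves (1) and (2). Let $M$ be a connected open neighborhood of $\partial M$ that is an algebraic space of finite type.

\emph{Ampleness.} The number $M_x\cdot C_{xy}$ is the self-intersection of $C_{xy}$ in $M_y$. Let $j$ be the type missing from the edge $xy$. By (2),
\begin{equation}\label{eq:raw}
M_x\cdot C_{xy}=-1\ \text{ if }\type(x)<j,\qquad M_x\cdot C_{xy}=-q\ \text{ if }\type(x)>j .
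\end{equation}
These numbers become symmetric after rescaling. Put
\[
\kappa=q^{1/3},\qquad\hM_x=\kappa^{-\type(x)}M_x,\qquad\hC_{xy}=\kappa^{j}C_{xy}.
\]
For every edge $x\to y$ and each of its apexes $z$, we then have
\begin{equation}\label{eq:int}
\hM_x\cdot\hC_{xy}=-\kappa^2,\qquad\hM_y\cdot\hC_{xy}=-\kappa,\qquad\hM_z\cdot\hC_{xy}=1 .
\end{equation}
The other components miss $C_{xy}$. So $\sum_x\hM_x$ has degree $\kappa^3+1-\kappa^2-\kappa=(\kappa-1)^2(\kappa+1)>0$ on every $\hC_{xy}$. Approximate its three coefficients by rationals and clear denominators. This gives a divisor $H$ of positive degree on every $C_{xy}$.

The surface $M_x$ lies in a flag variety. Let $h$ and $h^*$ be the restrictions of the two hyperplane classes. Each has degree $1$ on one of the two families of curves $C_{xy}\subset M_x$, and degree $0$ on the other. These curves generate $\operatorname{Pic}(M_x)$, and the degree of $H$ is constant on each family. So $H|_{M_x}$ is a combination of $h$ and $h^*$ with positive integer coefficients, and it is very ample. Hence $\cO(H)|_H$ is ample. After shrinking $M$, Lemma~\ref{lem:model} provides $W$.
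\end{proof}

\section{From cochains to branched covers}\label{sec:cover}

Let $S$ and $\alpha$ be as in Theorem~\ref{thm:ext}. In this section $\Phi$ may be any finite group.

Take the trivial $\Phi$-torsor on each $M_x$ with $x\notin S$, and glue along $C_{xy}$ by $\alpha(x,y)$. The gluings are compatible at the triple points, because the corresponding triangles are not violated. By descent of \'etale covers along finite surjections~\cite[IX]{SGA1}, we get a $\Phi$-torsor $\mathcal T_\alpha$ on $\bigcup_{x\notin S}M_x$.

Conversely, every $\Phi$-torsor on $\partial M$ is trivial on each $M_x$, since smooth projective rational surfaces are simply connected. A choice of trivializations turns it into an element of $Z^1(X,\Phi)$.

\begin{proposition}\label{prop:cover}
There is a set $S'\supseteq S$ with $|S'|\le C_1|S|$ and the following property. If $S'\ne X(0)$, there is a $\Phi$-torsor on an open subset of $M$ containing $\bigcup_{x\notin S'}M_x$ whose restriction to this union is that of $\mathcal T_\alpha$.
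\end{proposition}

The uniformity of $C_1$ comes from the next lemma. Let $\omega=\cO(K_M)$ be the canonical bundle.

\begin{lemma}\label{lem:sep}
Let $\Sigma\subset\partial M$ be a finite set with at most one point on each $M_x$. Then the sections of $\omega(6H)$ on $M$ take arbitrary prescribed values on $\Sigma$.
\end{lemma}

\begin{proof}
Every irreducible curve $\gamma\subset W$ satisfies $H\cdot\gamma\ge\sum_{s\in\Sigma}\mult_s\gamma$. If $\gamma\not\subset\partial M$, this holds because the effective divisor $H$ passes through $\Sigma$. If $\gamma\subset M_x$, it holds because at most one point contributes and $H|_{M_x}$ is very ample.

Let $\rho$ be the blow-up of $W$ at $\Sigma$, with exceptional divisor $E$. We have just shown that $\rho^*H-E$ is nef. Since $\rho^*H-\varepsilon E$ is ample for small $\varepsilon>0$, the divisor $2\rho^*H-E$ is ample. Extend $\omega$ to a coherent sheaf on $W$, and apply Serre vanishing to its pullback twisted by $3m(2\rho^*H-E)$. For large $m=p^e$, this shows that the sections of $\omega(6mH)$ have arbitrary jets modulo $\mathfrak m_s^{3m}$ at all $s\in\Sigma$ simultaneously.

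As $M$ is smooth, the trace of the $e$-th power of Frobenius is a surjection of $\cO_M$-modules
\[
\mathrm{Fr}^e_*\big(\omega(6mH)\big)\longrightarrow\omega(6H).
\]
The value at $s$ of the trace of a section depends only on that section modulo the $m$-th powers of three local coordinates. The ideal they generate contains $\mathfrak m_s^{3m}$. So the traces of global sections take arbitrary values on $\Sigma$.
\end{proof}

We also use Grothendieck's Lefschetz theorem in the following form.

\begin{thm}[{\cite[X, 2.2 and 2.3]{SGA2}}]\label{thm:lef}
Let $P$ be an ample effective Cartier divisor on a projective variety. Assume that the variety has depth at least $2$ at all closed points, and depth at least $3$ at the closed points of $P$. Then every finite \'etale cover of $P$ extends to an open neighborhood of $P$, and morphisms of covers extend uniquely. In particular, $\Phi$-torsors extend.
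\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
\emph{Step 1: a boundary divisor.} By adjunction and \eqref{eq:raw}, the degree $K_M\cdot C_{xy}$ depends only on $q$ and the type of the edge. Consider the $3\times3$ matrix of degrees of the divisors $\sum_{\type(x)=i}\hM_x$ on the three types of curves $\hC_{xy}$. By \eqref{eq:int} it is circulant, with eigenvalues $(1-\kappa w)(1-\kappa^2w^2)$ for $w^3=1$. So it is invertible.

It follows that there are an integer $b\ge7$ and a divisor $B=\sum_xb_{\type(x)}M_x$ with positive rational coefficients, such that $B$ and $K_M+bH$ have the same degree on each $C_{xy}$. They then have the same degree on every curve in $\partial M$. The numbers $b,b_0,b_1,b_2$ depend only on $q$. Fix an integer $r\ge\max_ib_i$.

\emph{Step 2: the set $S'$.} Let $V\subseteq H^0(M,\omega(6H))$ consist of the sections that vanish to order at least $r$ along each $M_x$ with $x\in S$. Impose these conditions one order and one component at a time. At each of the $r|S|$ steps, the quotient embeds in the space of sections of a line bundle on some $M_x$. The classes of these line bundles lie in a finite set that depends only on $q$. So $V$ has codimension at most $C_2|S|$, where $C_2=C_2(q)$.

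Let $\fb\subseteq\cO_M$ be the base ideal of $V$, and let $S'$ be the set of $x$ for which $M_x$ contains a base point. Then $S\subseteq S'$. Choose a maximal set $\Sigma$ of base points in $\partial M$ with at most one point on each component. By Lemma~\ref{lem:sep}, $|\Sigma|\le C_2|S|$. By maximality, every base point in $\partial M$ lies on one of the at most $3|\Sigma|$ components that meet $\Sigma$. Hence
\[
|S'|\le3(2\nu+1)C_2|S|=:C_1|S| .
\]
Assume from now on that $S'\ne X(0)$. In particular $\fb\ne0$.

\emph{Step 3: an ample divisor that carries $\mathcal T_\alpha$.} Ideals on smooth threefolds can be principalized in every characteristic~\cite{CP,Cut}. So there is a composition $\pi:M_1\to M$ of blow-ups with smooth centers over the base locus, such that $\fb\cO_{M_1}=\cO(-E_1)$ for a divisor $E_1$. Let $E_2$ be an effective exceptional divisor such that $-E_2$ is $\pi$-ample. For a small rational $\varepsilon>0$, put
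\[
A=\pi^*B-E_1-\varepsilon E_2 .
\]
On $\pi^{-1}(\partial M)$, the divisor $A$ is numerically equivalent to
\[
\big(\pi^*(K_M+6H)-E_1\big)+\big((b-6)\pi^*H-\varepsilon E_2\big).
\]
The first summand is globally generated and the second is ample. So $A$ is ample on $\pi^{-1}(\partial M)$.

Write a positive integral multiple of $A$ as $P-N$, where $P$ and $N$ are effective and have no common component. We have $E_1\ge r\pi^*\sum_{x\in S}M_x$, and therefore
\[
A\le\pi^*\sum_{x\notin S}b_{\type(x)}M_x .
\]
So $P$ lies over $\bigcup_{x\notin S}M_x$. Thus $P$ is projective, and $\mathcal T_\alpha$ pulls back to a torsor on $P$. (Nilpotents do not affect \'etale covers.)

Let $M_2$ be the blow-up of $M_1$ along the scheme $P\cap N$. If $f$ and $g$ are local equations of $P$ and $N$, then $M_2$ is locally the hypersurface $ft_1=gt_0$ in $M_1\times\PP^1$. So $M_2$ is integral and Cohen--Macaulay. The equation $t_0=0$ defines a Cartier divisor $P_2\cong P$. It is disjoint from the divisor $N_2$ defined by $t_1=0$, and $P_2-N_2$ is the pullback of $P-N$. Hence $\cO(P_2)|_{P_2}\cong\cO(P-N)|_P$, which is ample.

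\emph{Step 4: extension.} By Lemma~\ref{lem:model} and Theorem~\ref{thm:lef}, the torsor on $P_2$ extends to an open neighborhood of $P_2$ in $M_2$. Let $x\notin S'$. Near $M_x$ the divisors $E_1$, $E_2$ and $N$ vanish, the map $M_2\to M$ is an isomorphism, and $P_2$ contains $M_x$. This gives the required torsor.
\end{proof}

\section{The branch locus}\label{sec:branch}

Normalize $M$ in the torsor of Proposition~\ref{prop:cover}. This gives a finite map $\widetilde M\to M$ with an action of $\Phi$. By the Zariski--Nagata purity theorem its branch locus is a divisor, and this divisor meets $M_x$ only for $x\in S'$. We show that it misses $\partial M$ altogether.

Throughout this section we assume $|S'|\le\theta|X(0)|$, with $\theta>0$ small enough in terms of $q$. We first treat the components of the branch locus that do not lie in $\partial M$.

\begin{lemma}\label{lem:interior}
Let $R$ be an effective divisor on $M$ with no component in $\partial M$. If $R$ meets at most $\theta|X(0)|$ of the surfaces $M_x$, then it meets none of them.
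\end{lemma}

\begin{proof}
\emph{Curve classes.} For edges $x\to y$ and $z\to x$, define classes on $M_x$ by
\[
u_x^+=\kappa^2\hC_{xy}+\sum_{z'\text{ apex of }xy}\hC_{z'x},\qquad
u_x^-=\kappa\,\hC_{zx}+\sum_{y'\text{ apex of }zx}\hC_{xy'} .
\]
By \eqref{eq:int}, the number $\hM_w\cdot u_x^+$ is $1$ for every out-neighbor $w$ of $x$, and $0$ for every in-neighbor. For $u_x^-$ the two roles are exchanged. So these numerical classes do not depend on $y$ and $z$, and they are positive multiples of $h$ and $h^*$ in some order. We also have
\[
\hM_x\cdot u_x^+=-\lambda,\qquad\hM_x\cdot u_x^-=-\lambda',\qquad\text{where }\lambda=2\kappa^4+\kappa,\quad\lambda'=\kappa^5+2\kappa^2 .
\]
Intersecting with the neighbors of $x$ gives
\begin{equation}\label{eq:sums}
\sum_{x\to y}\hC_{xy}\equiv(q+1)u_x^--\kappa u_x^+,\qquad\sum_{z\to x}\hC_{zx}\equiv(q+1)u_x^+-\kappa^2u_x^- .
\end{equation}
For $z\to x$, the class $u_x^+-\hC_{zx}$ is a nonnegative combination of the boundary curves of $M_x$, as we see by choosing $y$ to be an apex of $zx$. By \eqref{eq:int} it meets every boundary curve nonnegatively. So it is nef on $M_x$.

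Put $\mu^\pm(x)=R\cdot u_x^\pm$. Since $R|_{M_x}$ is effective,
\begin{equation}\label{eq:pos}
\mu^+(x)\ge0,\qquad R\cdot(u_x^+-\hC_{zx})\ge0\quad\text{for all }z\to x .
\end{equation}

\emph{A potential.} In the sum $\sum_{x\to y}u_y^--\sum_{z\to x}u_z^+$, write each term using its edge to $x$. The curves of the edges in the link of $x$ cancel. By \eqref{eq:sums}, what remains is
\[
\kappa\sum_{x\to y}\hC_{xy}-\kappa^2\sum_{z\to x}\hC_{zx}\equiv\lambda u_x^--\lambda'u_x^+ .
\]
Intersecting with $R$ gives $(\lambda-T)\mu^-=(\lambda'-T^*)\mu^+$. We have $3q<\lambda<\nu$, because
\[
\lambda-3q=\kappa(\kappa-1)^2(2\kappa+1),\qquad\nu-\lambda=(\kappa-1)^2(\kappa+1)(\kappa^3+\kappa^2+1).
\]
The eigenvalues of $T$ on the functions of the type have modulus $\nu$. So $\lambda-T$ is invertible, by $(A)$. Put $G=(\lambda-T)^{-1}\mu^+$. Then also $\mu^-=(\lambda'-T^*)G$. In other words, $R$ and $R_G=-\sum_xG(x)\hM_x$ have the same degree on every $u_x^\pm$.

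Let $\gamma_k(x)$ be the sum of the curves $\hC_{x_{k-1}x_k}$ over the straight paths of length $k$ from $x$. For an edge $x\to y$, the sum of $\hC_{yw}$ over its straight continuations equals
\[
\sum_{y\to w}\hC_{yw}-u_y^-+\kappa\hC_{xy}.
\]
Modulo the span of the classes $u^\pm$, equation \eqref{eq:sums} therefore gives $\gamma_1(x)\equiv0$ and $\gamma_{k+1}(x)\equiv\kappa\gamma_k(x)$. So $R$ and $R_G$ also have the same degree on every $\gamma_k(x)$.

\emph{Concavity.} For $x\to y$, equation \eqref{eq:int} gives
\[
R_G\cdot(u_y^+-\hC_{xy})=2\kappa^4G(y)-\kappa^2G(x)-\sum_wG(w),
\]
where $w$ runs over the straight continuations of $x\to y$. Sum this over the last edges of the straight paths of length $k$ from a given vertex. In the sum we may replace $R_G$ by $R$, so it is nonnegative by \eqref{eq:pos}. Put $g_0=\nu q^{-2}G$, and $g_k=\kappa^{-4k}T_{k,0}G$ for $k\ge1$. By $(C)$, the sum equals $\kappa^{4k+4}(2g_k-g_{k-1}-g_{k+1})$. Hence, pointwise,
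\[
2g_k-g_{k-1}-g_{k+1}\ge0\qquad(k\ge1).
\]
Multiplying by $k$ and adding over $1\le k\le n$ gives $g_0\le(n+1)g_n-ng_{n+1}$.

On the other hand, we can iterate the identity $G=\lambda^{-1}\mu^++\lambda^{-1}TG$. Since $\mu^+\ge0$, this gives $G\ge\lambda^{-1}\mu^++\lambda^{-n}T^nG$. Together the two bounds yield the pointwise inequality $0\le\mu^+\le Q_n\mu^+$, where
\[
Q_n=\lambda\Big(\frac{q^2}{\nu}\big((n+1)\kappa^{-4n}T_{n,0}-n\kappa^{-4n-4}T_{n+1,0}\big)-\lambda^{-n}T^n\Big)(\lambda-T)^{-1}.
\]
As $\kappa^4>q$ and $\lambda>3q$, property $(A)$ shows that $Q_n$ has norm at most $1/2$ on $L^2_0$ for some $n=n(q)$. Its norm on the functions of the type is a constant $C_3(q)$. By \eqref{eq:small},
\[
|\mu^+|^2\le\langle Q_n\mu^+,\mu^+\rangle\le\big(\tfrac12+3\theta C_3\big)|\mu^+|^2 .
\]
For small $\theta$ this forces $\mu^+=0$. Then $G=0$ and $\mu^-=0$. So the effective divisor $R|_{M_x}$ has degree zero against the ample class $u_x^++u_x^-$, and it is empty.
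\end{proof}

After shrinking $M$ around $\partial M$, we may thus assume that the branch locus is $\bigcup_{x\in S_0}M_x$ for some $S_0\subseteq S'$. The next lemma is the only place where \eqref{eq:adm} is used.

\begin{lemma}\label{lem:tame}
The inertia groups of $\widetilde M\to M$ along the $M_x$ have order prime to $p$.
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is abelian and $q\ge16$. It suffices to show that every character $\chi$ of $\Phi$ of $p$-power order is unramified. Let $m(x)$ be the Swan conductor of $\chi$ along $M_x$. It is a nonnegative integer, and it vanishes exactly when $\chi$ is unramified along $M_x$. Put $\mathrm{Sw}=\sum_xm(x)M_x$, and let $E$ be its support. Kato's refined Swan conductor is a section of $\Omega^1_M(\log E)(\mathrm{Sw})|_E$ that is nonzero on each component of $E$~\cite[3.4]{Kato}.

Suppose that $m(x)>0$, and put $E'=E-M_x$. Let $\ell\subset M_x$ be a general line of the plane. The restriction of $\Omega^1_M(\log E)$ to $M_x$ is an extension of $\cO$ by a subsheaf of $\Omega^1_{M_x}(E')$, and $\Omega^1_{M_x}|_\ell\cong\cO(-1)\oplus\cO(-2)$. Kato's section is nonzero on $\ell$, so $(\mathrm{Sw}+E')\cdot\ell\ge0$.

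The line $\ell$ meets $M_y$ once for each neighbor $y$ of the larger type, and it misses the other neighbors. Since $m(y)+1\le2m(y)$ when $m(y)>0$, we obtain
\[
(-M_x\cdot\ell)\,m(x)\le2\sum_ym(y),
\]
where $y$ runs over the neighbors of the larger type. The class of $\ell$ is the sum of one strict transform and $q+1$ exceptional curves. By \eqref{eq:raw}, $-M_x\cdot\ell$ equals $q+2$, $2q+1$ and $q(q+2)$ for $x$ of type $0$, $1$ and $2$ respectively.

Let $m_i$ be the restriction of $m$ to type $i$, and put $\tau=3q+\nu\sqrt{3\theta}$. By $(A)$ and \eqref{eq:small},
\[
(q+2)|m_0|\le2\tau|m_2|,\qquad(2q+1)|m_1|\le2\tau|m_2|,\qquad q(q+2)|m_2|\le2\tau|m_1| .
\]
For $q\ge16$ we have $q(q+2)(2q+1)>36q^2$. So for small $\theta$ the last two inequalities give $m_1=m_2=0$, and then the first gives $m_0=0$.
\end{proof}

\begin{lemma}\label{lem:boundary}
The set $S_0$ is empty.
\end{lemma}

\begin{proof}
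We first prove the following local statement.
\begin{quote}
$(*)$ An edge with no endpoint in $S_0$ cannot have exactly one apex in $S_0$.
\end{quote}
Suppose that $xy$ is such an edge, with apex $z\in S_0$. Then $C_{xy}\cong\PP^1$ meets the branch locus in a single point, where it crosses $M_z$ transversally. By Lemma~\ref{lem:tame} and Abhyankar's lemma~\cite[XIII]{SGA1}, near this point the cover is \'etale locally a union of Kummer covers $w^e=f$. Here $f$ is an equation of $M_z$, and $e>1$ is prime to $p$. Restricting to $C_{xy}$ gives a tame cover of $\PP^1$ branched at exactly one point. This contradicts the Riemann--Hurwitz formula, and $(*)$ follows.

Suppose now that $S_0\ne\emptyset$, and lift it to $\cB$. For $x\in S_0$, choose a random sector with tip $x$, according to the measure invariant under the stabilizer of $x$. Its \emph{row} $k$ consists of the $k+1$ vertices at vector distances $(i,j)$ with $i+j=k$. Let $s_k$ be the probability that row $k$ meets $S_0$. Let $s'_k$ be the probability that row $k-1$ meets $S_0$ and row $k$ does not. Thus $s_0=1$ and $s_0'=0$.

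Each vertex of row $k-1$ is an apex of an edge of row $k$. So in the event that defines $s_k'$, statement $(*)$ gives an edge of row $k$ with an outer apex in $S_0$. By $(B)$, given the rows up to $k$, this apex belongs to row $k+1$ with probability $1/q$. Also, rows $k$ and $k+1$ both meet $S_0$ with probability $s_k-s'_{k+1}$. These two events are disjoint, so
\[
s_{k+1}\ge(s_k-s'_{k+1})+s'_k/q .
\]
Since $s'_{k+1}\le s_k$, it follows that
\[
s_{k+1}+q^{-1/2}s'_{k+1}\ \ge\ q^{-1/2}\big(s_k+q^{-1/2}s'_k\big).
\]
By induction, and because $s'_k\le s_{k-1}$, we get $s_k+s_{k-1}\ge q^{-k/2}$ for all $k\ge1$.

On the other hand, each vertex of the random sector is uniformly distributed on its sphere. Apply $(A)$, $(B)$ and \eqref{eq:small} to $\langle T_{i,j}1_{S_0},1_{S_0}\rangle$. This shows that the average of $s_k$ over $x\in S_0\subseteq X(0)$ is at most
\[
(k+1)\big(C_0(k+1)^3q^{-k}+3\theta\big).
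\]
Choosing first $k=k(q)$ large and then $\theta$ small gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Fix $\theta<1$ small enough for the three lemmas, and put $\theta_0=\theta/C_1$. Let $S'$ be given by Proposition~\ref{prop:cover}. By Lemmas~\ref{lem:interior}--\ref{lem:boundary}, the map $\widetilde M\to M$ restricts to a $\Phi$-torsor on all of $\partial M$. On $\bigcup_{x\notin S'}M_x$ this torsor agrees with $\mathcal T_\alpha$. Trivialize it on every $M_x$, using the given trivialization of $\mathcal T_\alpha$ when $x\notin S'$. The resulting cocycle $\zeta$ equals $\alpha$ on all edges disjoint from $S'$.
\end{proof}

We close with what is not proved here. The values $q=2,4,8$ are missing from Theorem~\ref{thm:main} only because of the estimate for wild ramification in Lemma~\ref{lem:tame}. Our constants depend on $q$, as do those of~\cite{KKL}. Finally, we do not settle Question~\ref{q} for $d\ge3$. The moduli problem of Section~\ref{sec:three} makes sense in every dimension. But a cohomology class of degree $d-1$ can fail to extend across subvarieties of higher codimension, and Section~\ref{sec:branch} treats only divisors.

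\end{document}
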